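\documentclass[10pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Mbar}{\overline M}
\newcommand{\ghat}{\widehat g}
\newcommand{\calA}{\mathcal A}
\newcommand{\calD}{\mathcal D}
\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}
\newcommand{\calV}{\mathcal V}
\newcommand{\del}{\partial}
\newcommand{\vep}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\numberwithin{equation}{section}

\begin{document}
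\title[Ricci flow on asymptotically hyperbolic three-manifolds]{Global convergence of the Ricci flow\\ on asymptotically hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the normalized Ricci flow with surgery on a three-manifold which admits a convex cocompact hyperbolic structure. We prove that, starting from any asymptotically hyperbolic metric, the flow undergoes only finitely many surgeries and then converges exponentially to the hyperbolic metric with the same conformal infinity. There is no hypothesis of smallness, symmetry or sign of curvature. The proof uses a Lyapunov functional which is finite in infinite volume, a least area argument which does not presuppose the persistence of hyperbolic pieces, and a bound for the convex hull of the thin part in terms of the conformal infinity. As an application of the same functional, we prove positivity of the volume-renormalized mass relative to every convex cocompact hyperbolic three-manifold.
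\end{abstract}

\maketitle

\section{Introduction}

The local theory of geometric heat flows on noncompact manifolds is now well developed. Bahuaud, Guenther, Isenberg and Mazzeo \cite{BGIM} showed that a large class of elliptic operators on manifolds of bounded geometry generate analytic semigroups on H\"older spaces, and deduced wellposedness of the corresponding nonlinear flows. Their motivation was the study of long-time stability and convergence, and the geometry they treat in most detail is the asymptotically hyperbolic one. Methods of this kind show that the set of metrics which flow to a stable Einstein metric is open \cite{BGI}. They do not say how large this set is. Our goal in this paper is to prove that for the Ricci flow in dimension three, once surgery is allowed, every asymptotically hyperbolic metric flows to an Einstein metric whenever the topology permits one.

Let us describe the setting. Let $\Mbar$ be a compact, connected, oriented three-manifold with nonempty boundary $Y$ and interior $M$, and let $x$ be a boundary defining function. A metric $g$ on $M$ is \emph{asymptotically hyperbolic} (AH) if $x^2g$ extends to a smooth metric on $\Mbar$ for which $|dx|=1$ along $Y$. The conformal class induced on $Y$ is the \emph{conformal infinity} of $g$. The natural evolution equation for these metrics is the normalized Ricci flow
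\begin{equation}\label{nrf}
\del_t g=-2E(g),\qquad E(g):=\Ric(g)+2g .
\end{equation}
Its AH stationary points are the convex cocompact hyperbolic metrics. By Thurston's theorem, these exist exactly when $\Mbar$ is irreducible and $\pi_1M$ contains no copy of $\ZZ^2$. We then call $\Mbar$ \emph{hyperbolizable}. Examples are the ball, all handlebodies, and the product of an interval with a closed surface of genus at least two.

Bahuaud \cite{Bahuaud} proved that \eqref{nrf} preserves the AH condition for a short time. Convergence is known, in various dimensions and topologies, for initial metrics close to hyperbolic space or to a stable Poincar\'e--Einstein metric \cite{SSS,QSW,BamlerSym,KY}. For large data, Bahuaud and Woolgar \cite{BW} proved convergence for rotationally symmetric metrics under a curvature sign condition, and Bahuaud, Guenther and Isenberg \cite{BGI} extended this to nearby metrics. In general one must allow for neckpinches, and we use Perelman's flow with surgery, in the form developed for open manifolds by Bessi\`eres, Besson and Maillot \cite{BBM1,BBM2}. Its properties are recalled in \S\ref{sec:surgery}. Our main result is the following.

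\begin{maintheorem}\label{thm:main}
Let $\Mbar$ be hyperbolizable, let $g_0$ be any AH metric on $M$, and let $h$ be the convex cocompact hyperbolic metric on $M$ with the same conformal infinity. Let $g(t)$ be a normalized Ricci flow with surgery with $g(0)=g_0$. Then $g(t)$ exists for all $t\geq0$, there are only finitely many surgeries, and $g(t)$ converges to a complete hyperbolic metric $g_\infty$. For every $k\in\mathbb N$ and $\lambda<1$,
\[
\|g(t)-g_\infty\|_{\mathcal C^k(M,g_\infty)}=O(e^{-\lambda t})\qquad\text{as } t\to\infty .
\]
Moreover, $|g_\infty-g_0|_{g_0}$ tends to zero at infinity, and $g_\infty$ is isometric to $h$.
\end{maintheorem}

The corresponding statement for closed hyperbolic manifolds comes from Perelman's work \cite{P2}, and the long-time behavior in finite volume is studied in \cite{BBM2}. Flat counterparts were obtained by Li \cite{Li} for asymptotically Euclidean metrics of nonnegative scalar curvature, and recently by Lott \cite{Lott} for the three-torus. To our knowledge, Theorem \ref{thm:main} is new even when $\Mbar$ is a ball.

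The analysis of Hamilton \cite{Hamilton} and Perelman uses finiteness of volume in two essential ways: to show that the thick part becomes hyperbolic, and, through Mostow rigidity, to show that the hyperbolic pieces persist in time. In our setting the volume is infinite, hyperbolic structures deform, and the non-hyperbolic region could a priori spread into the ends. Three ideas replace the finite volume arguments.

The first is to use the functional
\[
\calH(g)=\int_M\Big[\Big(\frac14+\frac{R_-^2}{48}\Big)\,dV_g-dV_h\Big],\qquad R_-=\max\{-R,0\},
\]
where $R$ is the scalar curvature. The integral of $R_-^2$ appears in Anderson's approach to geometrization \cite{Anderson}. The particular combination above decreases along the flow and at surgeries, and it is stationary at $h$, so cutting the metric off near infinity produces only a quadratic error. We show that $\calH\geq0$ by transplanting $g$ into closed manifolds, using a theorem of Brooks, and applying Perelman's volume inequality there. It follows that the thick part becomes hyperbolic.

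The second idea is a variant of Hamilton's least area argument. We follow a curve backward in time, keeping it in the thick part. Its length grows at a slow exponential rate, while areas of spanning discs decay forward in time at a definite exponential rate. This shows that all hyperbolic limits are incompressible, with no appeal to rigidity.

The third is to consider the convex hull of the thin part. Since the conformal infinity is fixed, a rescaling argument bounds the geometry of the boundary of this hull, and $\calH$ then bounds its volume. Together with incompressibility, these bounds rule out cusps in the limit.

The positivity of $\calH$ also has a static consequence. Let $M'$ be a connected oriented three-manifold. We say that $M'$ \emph{dominates} $M$ if there is a proper map $f:M'\to M$ and a compact set $K\subset M$ such that $f$ restricts to an orientation-preserving diffeomorphism from $f^{-1}(M\setminus K)$ to $M\setminus K$. We use $f$ to identify the ends. Dahl, Kr\"oncke and McCormick \cite{DKM} introduced the volume-renormalized mass $m_{VR}(g)$ of a metric asymptotic to $h$; the definition is recalled in \S\ref{sec:app}.

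\begin{maintheorem}\label{thm:mass}
Let $(M,h)$ be a convex cocompact hyperbolic three-manifold, and let $M'$ dominate $M$. Let $g$ be a smooth metric on $M'$ such that $R+6$ is integrable and $|\nabla^j(g-h)|_h\leq Cx^{\mu}$ near infinity for $j\leq2$ and some $\mu>1$. Then
\[
m_{VR}(g)\geq\frac1{12}\int_{M'}(36-R_-^2)\,dV_g .
\]
In particular, if $R\geq-6$ then $m_{VR}(g)\geq0$, and equality implies that $g$ is hyperbolic.
\end{maintheorem}

The interior of every compact oriented three-manifold bounded by a sphere dominates $\HH^3$, so in that case there is no topological restriction. Positivity was proved in \cite{DKM} for $M'=\mathbb R^3$, building on work of Brendle and Chodosh \cite{BC}, and by Kr\"oncke, Oronzio and Pinoy \cite{KOP} under a homological hypothesis. Local results appear in \cite{HJS,DKM}.

The paper is organized as follows. In \S\ref{sec:background} we collect the results from hyperbolic geometry and Ricci flow which are used without proof. In \S\ref{sec:infinity} we control the flow outside a linearly expanding region. The three steps above are carried out in \S\ref{sec:lyapunov}, \S\ref{sec:incompressible} and \S\ref{sec:hull}, and the proof of Theorem \ref{thm:main} is completed in \S\ref{sec:convergence}. Theorem \ref{thm:mass} is proved in \S\ref{sec:app}.

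\section{Background}\label{sec:background}

\subsection{Asymptotically hyperbolic metrics}
Fix a representative $\gamma$ of the conformal infinity with constant Gauss curvature $K_\gamma\in\{1,0,-1\}$. If $\Mbar$ is hyperbolizable, then $K_\gamma=1$ for the ball, $K_\gamma=0$ for the solid torus, and $K_\gamma=-1$ on all of $Y$ in every other case. For a tensor $T$ defined near infinity, we write $T=O(x^p)$ if $|\nabla^jT|_h\leq C_jx^p$ for all $j$.

By \cite{GL}, any AH metric has a collar with coordinates $(r,z)\in(r_*,\infty)\times Y$, $x=e^{-r}$, in which it takes the form
\begin{equation}\label{normalform}
dr^2+e^{2r}(\gamma+xb)+O(x^2)
\end{equation}
for a symmetric two-tensor $b$ on $Y$. For the hyperbolic metric $h$ we have $b=0$, and
\begin{equation}\label{hyp-asym}
\nabla^2r=h-dr^2+O(x^2),\qquad dV_h=\big(e^{2r}-\tfrac12K_\gamma+O(x^2)\big)\,dr\,dA_\gamma .
\end{equation}

We adjust the coordinates for $g_0$ slightly. Let $u=\tr_\gamma b$, let $b^\circ$ be the trace-free part of $b$, and define
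\begin{equation}\label{kdef}
k(t)=x\Big[\tfrac15e^{-5t}u\,dr^2+e^{2r}\big(e^{-t}b^\circ+\tfrac3{10}e^{-5t}u\,\gamma\big)\Big].
\end{equation}
The substitution $r\mapsto r-\frac1{10}ux$ transforms \eqref{normalform} into $dr^2+e^{2r}\gamma+k(0)+O(x^2)$. We pull $h$ back by a diffeomorphism of $\Mbar$ fixing $Y$, so that its collar is the one given by these new coordinates. Then
\begin{equation}\label{initial}
g_0=h+k(0)+O(x^2).
\end{equation}
We extend $r$ to a smooth function on $M$.

\subsection{Hyperbolic three-manifolds}
We use the following theorems. The book \cite{MardenBook} is a general reference.

\begin{enumerate}
\item[(H1)] (Thurston; Ahlfors, Bers, Kra, Maskit.) If $\Mbar$ is hyperbolizable, every conformal class on $Y$ is the conformal infinity of a convex cocompact hyperbolic metric on $M$. The injectivity radius of such a metric has a positive lower bound and tends to infinity in the ends. The limit set has measure zero.
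\item[(H2)] (Marden \cite{Marden}.) Suppose that a homeomorphism between the compactifications of two convex cocompact hyperbolic manifolds is homotopic on the boundary to a $K$-quasiconformal map. Then the two Kleinian groups are conjugate by a $K$-quasiconformal map of $S^2$. In particular, lengths of corresponding closed geodesics differ by a factor of at most $K$.
\item[(H3)] (Hyperbolic Dehn filling \cite{BO,Comar,Bromberg}.) Let $X$ be a compact manifold whose interior is a geometrically finite hyperbolic manifold of infinite volume with at least one cusp and no cusps of rank one. Let $X_i$ be obtained by gluing solid tori to all the cusp tori, and suppose that on each torus no slope is used infinitely often. Then for large $i$ the interior of $X_i$ has a convex cocompact hyperbolic metric. These metrics have closed geodesics with lengths tending to zero, and their conformal infinities converge in the Teichm\"uller space of $\del X_i\subset\del X$.
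\item[(H4)] (Brooks \cite{Brooks}; Agol \cite{Agol}.) A convex cocompact Kleinian group has arbitrarily small quasiconformal deformations which are subgroups of cocompact discrete groups. Every finitely generated subgroup of a cocompact discrete group of isometries of $\HH^3$ is an intersection of subgroups of finite index.
\item[(H5)] (Perelman.) If a closed oriented three-manifold $Z'$ has a map of nonzero degree to a closed hyperbolic manifold $Z$, then every metric on $Z'$ satisfies $\int(R_-/6)^{3/2}\,dV\geq\Vol(Z)$.
\end{enumerate}

The last result is usually stated as the inequality $\Vol(Z')\geq v_3\|Z'\|\geq\Vol(Z)$ for metrics with $R\geq-6$, where $\|Z'\|$ is the simplicial volume; see \cite[\S8]{P2}, \cite[\S93]{KL} and \cite{AST}. That inequality excludes metrics with $R\geq0$, so each conformal class contains a metric $\phi^4g$ with scalar curvature $-6$. Then $6\int\phi^6\leq\int R_-\phi^2$, and H\"older's inequality gives (H5).

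We fix $\iota\in(0,1)$ such that $10\iota$ is less than the Margulis constant. In a complete oriented hyperbolic three-manifold and for $\iota'\leq4\iota$, the set $\{\inj\leq\iota'\}$ is a locally finite disjoint union of compact tubes and cusp neighborhoods. Its complement is nonempty, and any path with endpoints in the complement is homotopic, relative to its endpoints, into the complement.

\subsection{Ricci flow with surgery}\label{sec:surgery}
If $G(s)$ solves the unnormalized Ricci flow, then $g(t)=e^{-4t}G((e^{4t}-1)/4)$ solves \eqref{nrf}. Thus unit scale for $g$ corresponds to Perelman's scale $\sqrt s$, and we state everything in terms of $g$. Since $M$ is irreducible, surgery can be performed without changing the manifold. This is the Ricci flow with bubbling-off of \cite{B3MP,BBM2}.

For $0<w<1$, we call $(y,t)$ \emph{$w$-thick} if $|\Rm|\leq w^{-2}$ on $B_t(y,w)$ and $\Vol B_t(y,w)\geq w^4$. By a \emph{normalized Ricci flow with surgery} we mean a flow with bubbling-off whose parameters are chosen as in \cite[\S\S5--6]{P2}. We use only the following properties.

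\begin{enumerate}
\item[(S1)] The singular times form a closed discrete set. Between them, $g(t)$ is a smooth solution of \eqref{nrf}. At a singular time it is smooth from the left and has a smooth right limit $g_+(t)$. On compact time intervals the metrics are complete, with bounded curvature and with injectivity radius bounded below.
\item[(S2)] At a singular time $g_+\leq g$, and the two metrics differ only in a locally finite union of embedded closed three-balls. On these balls $R(g_+)>0$. On their boundaries $R(g)\geq\Theta(t)$, where $\Theta>0$ and $\Theta(t)\to\infty$ as $t\to\infty$.
\item[(S3)] For $t\geq1$, an upper bound for $R$ at a point implies a bound for $|\Rm|$ at that point, independent of $t$.
\item[(S4)] Given $w$ and $A$, there are $\beta>0$, $Q\geq1$ and $T\geq1$ such that, if $t\geq T$ and $(y,t)$ is $w$-thick, then:
\begin{enumerate}
\item[(i)] the flow on $B_t(y,\beta)\times[t-\beta,t]$ is free of surgery and satisfies $|\Rm|\leq\beta^{-2}$;
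\item[(ii)] every $y'\in B_t(y,A)$ with $R(y',t)\geq Q$ has a canonical neighborhood. In particular, the ball about $y'$ of radius $\varrho=c_0R(y',t)^{-1/2}$ has $R>0$, $|\Rm|\leq\varrho^{-2}$ and volume at least $c_0\varrho^3$. Here $c_0\in(0,1)$ is universal.
\end{enumerate}
\end{enumerate}

Property (S3) is the Hamilton--Ivey estimate, and (S4) is \cite[Corollary 6.8 and Proposition 6.3(b)]{P2}. These are local estimates and do not involve the total volume. For their noncompact versions see \cite[\S3]{BamlerA} and \cite{BBM2}. The flow is constructed for initial metrics of bounded geometry in \cite{BBM1,BBM2}. It continues for all time unless at some time all of $M$ is covered by canonical neighborhoods, and so has $R>0$. Lemma \ref{lem:finite} excludes this for AH initial data.

\subsection{Evolution equations}
We write $\Delta=-\nabla^*\nabla$, $\sigma=\tr E=R+6$, and $\Ric^\circ$ for the trace-free Ricci tensor. In dimension three, $\Rm$ differs from the hyperbolic curvature tensor by a linear expression in $E$. Along \eqref{nrf},
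\begin{gather}
\del_tE=\Delta E+2E-2\sigma g+E*E,\qquad \del_t\,dV=-\sigma\,dV,\label{evolE}\\
\del_tR=\Delta R+2|\Ric^\circ|^2+\tfrac23R(R+6)=\Delta\sigma+2|E|^2-4\sigma.\label{evolR}
\end{gather}
Where the curvature is bounded, we regard \eqref{evolE} as a linear equation for $E$. In particular $(\del_t-\Delta)|E|\leq C|E|$ there. The maximum principle and (S2) give
\begin{equation}\label{Rmin}
\sigma\geq-Ce^{-4t}.
\end{equation}

\section{The flow near infinity}\label{sec:infinity}

From here through \S\ref{sec:convergence}, $g(t)$ is the flow in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:finite}
On any compact time interval, all surgeries take place in a compact subset of $M$. Outside this set $g(t)-h=O(x)$, uniformly in $t$. In particular, the metrics $g(t)$ are uniformly bi-Lipschitz to $h$ on this time interval.
\end{lemma}

\begin{proof}
Suppose that $g-h=O(x)$ at the beginning of an interval of smoothness. The curvature and all its derivatives are bounded on the interval. The maximum principle with barriers $Ce^{Ct}x$, applied to \eqref{evolE} and its derivatives, gives $E=O(x)$, and integrating in time gives $g-h=O(x)$. At the next singular time we therefore have $R<0$ on some set $\{r\geq L\}$. The components of this set are unbounded and miss the boundaries of the balls in (S2), so they miss the balls. We conclude by induction on the singular times.
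\end{proof}

We need a version of this which is uniform in time.

\begin{proposition}\label{prop:exterior}
There is $c>0$ such that the region $\{r\geq c(1+t)\}$ is free of surgery, and in this region $|(\nabla^h)^j(g(t)-h)|_h\leq C_je^{-t-r}$ for every $j$.
\end{proposition}

\begin{proof}
\emph{Step 1: finite speed of propagation.} Choose $w$ so that a point is $w$-thick whenever $|g-h|_h\leq\frac12$ and $|E|\leq1$ on the unit $h$-ball around it. Let $Q$ and $T$ be given by (S4) for this $w$ and $A=10$. Increase $T$ so that $\Theta(t)>Q$ for $t\geq T$, and set $d=c_0Q^{-1/2}/10$. For large constants $r_0$ and $c_1$, let
\[
\xi=r-r_0-c_1(t-T)_+ .
\]
We claim that $\{\xi\geq-3d\}$ is free of surgery, and that
\begin{equation}\label{boot}
|g-h|_h\leq\tfrac12\ \text{ if }\xi\geq-3d,\qquad |\nabla^hg|_h\leq1\ \text{ if }\xi\geq-2d,\qquad |E|\leq1\ \text{ if }\xi\geq0 .
\end{equation}
By Lemma \ref{lem:finite}, we may choose $r_0$ so that the claim holds for $t\leq T$, with the stronger bounds $|g-h|_h+|\nabla^hg|_h\leq\frac1{10}$ and $|E|\leq\frac14e^{-\xi}$ on $\{\xi\geq-3d\}$. Suppose that the claim holds up to some later time. In the next two paragraphs, constants are independent of this time and of $c_1$.

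Points with $\xi\geq1$ are $w$-thick, and $R<0$ where $\xi\geq0$. Each point with $-3d\leq\xi\leq0$ is within distance $6d$ of $\{\xi\geq0\}$, so by (S4)(ii) it cannot have $R=Q$. Hence $R<Q$ on $\{\xi\geq-3d\}$. As in Lemma \ref{lem:finite}, no surgery can touch this set. By (S3) the curvature is bounded on it, so $|E|\leq C_*$ there. Since $\xi$ does not decrease as we go back in time, Shi's local estimates bound all derivatives of the curvature on $\{\xi\geq-2d,\ t\geq T\}$.

On this last set, $|\nabla r|+|\Delta r|\leq C$ by \eqref{boot}. Thus for each $\Lambda\geq1$, the function $e^{-\Lambda\xi}$ is a supersolution of the linear inequality for $|E|$, provided $c_1\geq C\Lambda$. Fix $\Lambda\geq1$ with $C_*e^{-2\Lambda d}\leq\frac14$. The maximum principle gives
\[
|E|\leq\tfrac14e^{-\xi}+C_*e^{-\Lambda(\xi+2d)},
\]
so $|E|\leq\frac12e^{-\xi}$ where $\xi\geq0$. By interior estimates, $|\nabla^jE|\leq C_je^{-\xi}$ on $\{\xi\geq-2d,\ t\geq T\}$. At a fixed point of $M$ we have $\int_T^te^{-\xi}\,dt'\leq c_1^{-1}e^{-\xi(t)}$. Integrating \eqref{nrf} therefore bounds the first two quantities in \eqref{boot} by $\frac1{10}+C/c_1$. If $c_1$ is large, all three inequalities are improved, and the claim follows by continuity.

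Integrating the higher derivative bounds in the same way, we obtain
\begin{equation}\label{crude}
|(\nabla^h)^j(g-h)|_h\leq C_je^{-\xi}\leq C_j'e^{c_1t}x\qquad\text{on }\{\xi\geq0\}.
\end{equation}

\emph{Step 2: the leading term.} The level sets of $r$ in the metric $h+k(t)$ have shape operator $I-\frac x2(e^{-t}b^\circ+\frac12e^{-5t}uI)+O(x^2)$. The Riccati, Gauss and Codazzi equations then give
\[
\overline E:=E(h+k(t))=\tfrac x2\Big[e^{-5t}u\,dr^2+e^{2r}\big(e^{-t}b^\circ+\tfrac32e^{-5t}u\,\gamma\big)\Big]+O(x^2)=-\tfrac12\del_tk+O(x^2),
\]
uniformly in $t$. So $h+k$ solves \eqref{nrf} up to $O(x^2)$, and consequently $\overline E$ solves \eqref{evolE} for the metric $h+k$ up to $O(x^2)$. By \eqref{crude}, replacing this metric with $g$ produces an error of size at most $Ce^{c_1t}x^2$. Hence
\[
(\del_t-\Delta)|E-\overline E|\leq C|E-\overline E|+Ce^{c_1t}x^2\qquad\text{on }\{\xi\geq0\}.
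\]
At $t=0$ we have $|E-\overline E|\leq Cx^2$ by \eqref{initial}, and on $\{\xi=0\}$ we have $|E-\overline E|\leq C\leq C'e^{2c_1t}x^2$. The maximum principle gives $|E-\overline E|\leq Ce^{c_2t}x^2$ for some $c_2$. Integrating in time, $|g-h-k|_h\leq Ce^{c_2t}x^2$.

All derivatives of $g-h-k$ are bounded on $\{\xi\geq0\}$. By interpolation on unit balls, each of them is at most $C_j(e^{c_2t}x^2)^{3/4}$ on $\{\xi\geq1\}$. For large $c$, this is at most $C_je^{-t}x$ when $r\geq c(1+t)$. The tensor $k(t)$ satisfies the same bound by \eqref{kdef}.
\end{proof}

Fix a smooth function $\zeta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and set
\[
\ghat(t)=h+\zeta\big(r-2c(1+t)\big)\,(g(t)-h).
\]
Each $\ghat(t)$ equals $h$ outside a compact set. By Proposition \ref{prop:exterior},
\begin{equation}\label{hatclose}
\ghat(t)-g(t)\to0\quad\text{as }t\to\infty,\ \text{uniformly on $M$ with all derivatives.}
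\end{equation}

\section{A Lyapunov functional}\label{sec:lyapunov}

Let $F(R)=\frac14+\frac1{48}R_-^2$. This function is convex and $\mathcal C^1$, with $F(-6)=1$ and $F'(-6)=-\frac14$. Convexity and Young's inequality give
\begin{equation}\label{Fineq}
F\geq\tfrac14,\qquad F\geq1-\tfrac14\sigma,\qquad F\geq(R_-/6)^{3/2}.
\end{equation}
Suppose that $M'$ dominates $M$ and that $g$ is a metric on $M'$ equal to $h$ near infinity. Let $K=\{r\leq L\}$ and $K'=f^{-1}(K)$ with $L$ large, and define
\[
\calH(g)=\int_{K'}F(R)\,dV_g-\Vol_h(K).
\]
This does not depend on $L$. Only the case $M'=M$ is needed for Theorem \ref{thm:main}.

\begin{proposition}\label{prop:positive}
For every such metric, $\calH(g)\geq0$.
\end{proposition}

\begin{proof}
Choose $K$ so that $g=h$ near $\del K'$. We may assume that the Kleinian group of $h$ is nonelementary. Indeed, if it is trivial or cyclic, then $K$ embeds isometrically in a Schottky manifold, obtained by adding generators with very small isometric circles.

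By (H4) there are deformations $\Gamma_j$ of this group, contained in cocompact groups $\Gamma_j^*$, and embeddings of $K$ in $\HH^3/\Gamma_j$ whose induced metrics $h_j$ converge smoothly to $h$. Let $\widetilde K\subset\HH^3$ be a compact set projecting onto $K$. Only finitely many elements of $\Gamma_j^*\setminus\Gamma_j$ move $\widetilde K$ to meet itself. By (H4), some subgroup $\Gamma'_j\supset\Gamma_j$ of finite index in $\Gamma_j^*$ contains none of them. Then $K$ embeds in the regular part of the compact orbifold $\HH^3/\Gamma_j'$. By Selberg's lemma this orbifold has a finite cover, of degree $d_j$ say, by an oriented manifold $Z_j$. The preimage of $K$ in $Z_j$ is a cover of $(K,h_j)$ of degree $d_j$.

Pull this cover back by $f:K'\to K$, and glue the result into $Z_j$ in place of the preimage of $K$. We obtain a closed manifold $Z_j'$ with a map of degree one to $Z_j$. Give it the hyperbolic metric outside the inserted piece. On the inserted piece use the lift of $g$, modified in a fixed collar of $\del K'$ so as to interpolate between $h$ and $h_j$. By (H5),
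\[
\Vol(Z_j)\leq\Vol(Z_j)+d_j\Big(\int_{K'}(R_-/6)^{3/2}\,dV_g-\Vol_h(K)+o(1)\Big).
\]
Cancel $\Vol(Z_j)$, divide by $d_j$, let $j\to\infty$, and use \eqref{Fineq}.
\end{proof}

Where $R<0$, the $L^2$ gradient of $\calH$ is
\begin{equation}\label{gradH}
\nabla\calH=\nabla^2F'(R)-(\Delta F'(R))\,g-F'(R)\Ric+\tfrac12F(R)\,g .
\end{equation}
If $R\equiv-6$ this equals $\frac14E$, so it vanishes at $h$. Next define
\[
\calD(g)=\tfrac1{12}R_-|\Ric^\circ|^2+\tfrac1{144}(R+6)(36-R_-^2).
\]
This is a continuous nonnegative function of the curvature, and it vanishes only when $E=0$. Since $|E|^2=|\Ric^\circ|^2+\frac13\sigma^2$,
\begin{equation}\label{Dlower}
\calD\geq\tfrac1{12}|E|^2\qquad\text{where }R\leq-1 .
\end{equation}

\begin{proposition}\label{prop:dissipation}
We have $\ \sup_t\calH(\ghat(t))<\infty\ $ and $\ \int_0^\infty\!\int_M\calD(\ghat)\,dV_{\ghat}\,dt<\infty$.
\end{proposition}

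\begin{proof}
At nonsingular times, $\del_t\ghat=-2E(\ghat)+P$, where $P$ is supported in the shell $\{0\leq r-2c(1+t)\leq1\}$. Both terms have compact support. By \eqref{evolE} and \eqref{evolR}, the derivative of $\calH$ in the direction $-2E(\ghat)$ is
\[
\int\Big[F'(R)\big(\Delta R+2|\Ric^\circ|^2+\tfrac23R\sigma\big)-\sigma F(R)\Big]dV=-\frac1{24}\int_{\{R<0\}}|\nabla R|^2\,dV-\int\calD\,dV .
\]
On the shell, both $P$ and $\nabla\calH(\ghat)$ are bounded by $Ce^{-t-r}$, by Proposition \ref{prop:exterior} and \eqref{gradH}. The volume element is comparable to $e^{2r}dr\,dA_\gamma$, so
\[
\frac d{dt}\calH(\ghat)\leq-\int_M\calD(\ghat)\,dV_{\ghat}+Ce^{-2t}.
\]
Surgeries occur only where $\ghat=g$. On the surgery balls, $F(R(g_+))\,dV_{g_+}=\frac14dV_{g_+}\leq F(R(g))\,dV_g$ by (S2), so $\calH$ does not increase at singular times. Now integrate and use Proposition \ref{prop:positive}.
\end{proof}

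With this estimate in place of volume monotonicity, we can follow Perelman's proof of \cite[Lemma 7.2]{P2}.

\begin{proposition}\label{prop:thick}
Let $t_i\to\infty$ and let $(y_i,t_i)$ be $w$-thick, with $w$ fixed. For every $A$, the set $B_{t_i}(y_i,A)\times[t_i-A,t_i]$ is free of surgery for large $i$, and on it $E\to0$ uniformly with all derivatives.
\end{proposition}

\begin{proof}
By (S4)(i) and Shi's estimates, the curvature and all its derivatives are bounded on $B_{t_i}(y_i,\beta/2)\times[t_i-\beta/2,t_i]$, and these sets are uniformly noncollapsed. The integral of $\calD(g)$ over them tends to zero, by Proposition \ref{prop:dissipation} and \eqref{hatclose}. Hence $E$ and its derivatives tend to zero on $\{y_i\}\times[t_i-\beta/2,t_i]$. The sequence was arbitrary, so this convergence is uniform over all $w$-thick points.

Now let $A\geq2$ and take $Q$ from (S4) for the radius $3A$. A point of $B_{t_i}(y_i,3A)$ with $R=Q$ would be $w'$-thick for a fixed $w'$. For large $i$ this contradicts the previous paragraph. Since $R(y_i,t_i)\to-6$, we conclude that $R<Q$ on this ball. By (S3) and Bishop--Gromov comparison, all points of $B_{t_i}(y_i,A)$ are uniformly thick. The assertion therefore holds on $B_{t_i}(y_i,A)\times[t_i-\beta',t_i]$ for some $\beta'>0$.

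Since the curvature tends to $-1$, we can take $\beta'$ to depend only on $A$ and on a positive lower bound for $\liminf\Vol B_{t_i}(y_i,1)$. The metrics change by $o(1)$ on this parabolic neighborhood, so this lower limit is the same at the times $t_i-\beta'$. We may thus repeat the argument finitely many times with the same $\beta'$. Doing so with $2A$ in place of $A$ proves the proposition.
\end{proof}

Consequently, a subsequence of $(M,g(t_i),y_i)$ converges to a complete hyperbolic manifold $H$. More precisely, there are embeddings $\Phi_i$ into $M$ of open sets exhausting $H$ such that $\Phi_i^*g(t_i-s)$ converges smoothly to the metric of $H$, locally uniformly on $H\times[0,\infty)_s$. We call $H$ a \emph{hyperbolic limit}. By \eqref{hatclose}, the metrics $\ghat(t_i)$ have the same limit.

For $\iota'>0$ define the \emph{thick part}
\[
\calG_t(\iota')=\big\{y\in M:\ \inj_{g(t)}(y)>\iota',\ \ -2<\sec_{g(t)}<-\tfrac12\ \text{ on }\overline B_t(y,1)\big\}.
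\]
This set is open and has compact complement. Points in its closure are $w$-thick, with $w$ depending only on $\iota'$.

\section{Incompressibility of hyperbolic limits}\label{sec:incompressible}

For a smooth embedded closed curve $\alpha$ in $M$, let $\ell_t(\alpha)$ be its length and $\kappa_t(\alpha)$ its total curvature with respect to $g(t)$. Set $m_t(\alpha)=1+\ell_t(\alpha)+\kappa_t(\alpha)$. If $\alpha$ is null-homotopic, let $\calA_t(\alpha)$ be the infimum of the areas of Lipschitz discs spanning it. The first lemma is the estimate of Hamilton \cite[\S11]{Hamilton} and Perelman \cite{P3}, for a fixed boundary curve.

\begin{lemma}\label{lem:area}
Suppose that $t-\tau$ is large, that a neighborhood of the null-homotopic curve $\alpha$ is free of surgery during $[t-\tau,t]$, and that $\alpha$ has total curvature at most $\kappa$ throughout this interval. Then
\[
\calA_t(\alpha)\leq e^{-\tau/2}\calA_{t-\tau}(\alpha)+2(\kappa-2\pi)(1-e^{-\tau/2}).
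\]
\end{lemma}

\begin{proof}
At each time the metric has bounded geometry. By the theorems of Morrey and Heinz--Hildebrandt, the infimum is attained by a branched minimal disc $D$ which is smooth up to the boundary; cf.\ \cite[Chapter 19]{MT}. By \eqref{Rmin} we may assume that $\sigma\geq-1$. If $K_D$ is the Gauss curvature of $D$, the Gauss equation gives
\[
\tr_DE=\tfrac12\sigma+1+\sec(TD)\geq\tfrac12+K_D .
\]
In the Gauss--Bonnet formula branch points have the favorable sign, so $\int_DK_D\geq2\pi-\kappa$. The area of $D$ has time derivative $-\int_D\tr_DE$. Thus the upper right derivative of $\calA$ is at most $-\frac12\calA+\kappa-2\pi$. The function $\calA$ is continuous between singular times and does not increase at them, because $g_+\leq g$. The lemma follows by integration.
\end{proof}

\begin{lemma}\label{lem:push}
There is $C_1$ such that the following holds for all large $t$. Any closed curve $\alpha\subset\calG_t(\iota)$ is joined by an annulus of area at most $C_1(1+\ell_t(\alpha))$ to a smooth embedded closed curve $\alpha'\subset\calG_t(2\iota)$ with $m_t(\alpha')\leq C_1(1+\ell_t(\alpha))$.
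\end{lemma}

\begin{proof}
We claim that there are constants $D$ and $D'$ such that, for large $t$:
\begin{itemize}
\item[a)] every point of $\calG_t(\iota)$ is within distance $D$ of $\calG_t(4\iota)$;
\item[b)] every path of length at most $2D+1$ with endpoints in $\calG_t(4\iota)$ is homotopic relative to its endpoints, through a disc of area at most $D'$, to a piecewise smooth path in $\calG_t(3\iota)$ whose length and total curvature are at most $D'$.
\end{itemize}
If either statement fails, take counterexamples with times and constants tending to infinity, and pass to a hyperbolic limit $H$. In case a), $H$ contains a point with $\inj>4\iota$, and its image under $\Phi_i$ gives a contradiction. In case b), the paths subconverge uniformly to a Lipschitz path in $H$ whose endpoints have $\inj\geq4\iota$. This path is homotopic to a smooth path in $\{\inj>3\iota\}$. Transplant one such homotopy by $\Phi_i$, and join it to the $i$th path by short geodesics. This gives uniform bounds, which is again a contradiction.

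Now divide $\alpha$ into at most $1+\ell_t(\alpha)$ arcs of length at most $1$. Join the division points to $\calG_t(4\iota)$ by a), and apply b) to each of the resulting paths. Concatenate the new paths, round the corners, and perturb the curve to make it embedded.
\end{proof}

\begin{lemma}\label{lem:isop}
There is $C_2$ such that $\calA_t(\alpha)\leq C_2\,m_t(\alpha)$ for all $t$ and all smooth embedded null-homotopic curves $\alpha\subset\calG_t(2\iota)$.
\end{lemma}

\begin{proof}
Let $I(t)$ be the supremum of $\calA_t(\alpha)/m_t(\alpha)$ over these curves. A closed curve in $\HH^3$ bounds a cone whose area is at most its length. Hence $I$ is bounded on compact time intervals, by Lemma \ref{lem:finite}.

Fix $\tau$ with $2C_1e^{-\tau/2}\leq\frac12$. Let $t$ be large, let $\alpha$ be as in the statement, and put $m=m_t(\alpha)$. We apply Proposition \ref{prop:thick} at each point of $\alpha$. It shows that a neighborhood of $\alpha$ is free of surgery during $[t-\tau,t]$, that $m_s(\alpha)\leq2m$ on this interval, and that $\alpha\subset\calG_{t-\tau}(\iota)$. How large $t$ must be does not depend on $\alpha$. Lemma \ref{lem:push} at time $t-\tau$ gives
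\[
\calA_{t-\tau}(\alpha)\leq2C_1m\,\big(1+I(t-\tau)\big).
\]
Lemma \ref{lem:area} with $\kappa=2m$ now yields $I(t)\leq\frac12(1+I(t-\tau))+4$. It follows that $I$ is bounded.
\end{proof}

\begin{proposition}\label{prop:incompressible}
Let $H$ be a hyperbolic limit and let $\alpha$ be a homotopically nontrivial closed curve in $H$. Then $\Phi_i(\alpha)$ is homotopically nontrivial in $M$ for all large $i$.
\end{proposition}

\begin{proof}
Suppose that $\Phi_i(\alpha)$ is null-homotopic along a subsequence. The free homotopy class of $\alpha$ contains either a closed geodesic or arbitrarily short closed horocycles. We may therefore assume that $\alpha$ is embedded and has total curvature less than $1$. Fix an annulus in $H$ joining $\alpha$ to an embedded curve in $\{\inj>2\iota\}$.

By Lemma \ref{lem:isop} there is $C_3$, independent of $\tau$, such that for each $\tau>0$ we have $\calA_{t_i-\tau}(\Phi_i\alpha)\leq C_3$ when $i$ is large. For such $i$, Lemma \ref{lem:area} applies with $\kappa=2$ and gives
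\[
0\leq e^{-\tau/2}C_3-4(\pi-1)(1-e^{-\tau/2}).
\]
This is false for large $\tau$.
\end{proof}

\section{The convex hull of the thin part}\label{sec:hull}

Proposition \ref{prop:incompressible} does not yet exclude cusps. A limit might have a cusp of rank one, or a cusp of rank two whose torus compresses in $M$ along longer and longer slopes. Both phenomena occur for sequences of convex cocompact hyperbolic metrics on a fixed manifold. To rule them out we must use that the conformal infinity is fixed.

\begin{proposition}\label{prop:dense}
There are times $t_i\to\infty$ and a constant $D$ such that $\int_M\calD(\ghat(t_i))\,dV\to0$ and every point of $(M,g(t_i))$ is within distance $D$ of $\calG_{t_i}(\iota)$.
\end{proposition}

The proof occupies this section. Using Proposition \ref{prop:dissipation}, choose nonsingular times $t_i\to\infty$ such that the metrics $g_i=\ghat(t_i)$ satisfy $\int\calD(g_i)\,dV\to0$. All geometric quantities below refer to $g_i$, constants are independent of $i$, and we pass to subsequences freely. Let $B_i=M\setminus\calG_{t_i}(\iota)$. We may assume that these compact sets are nonempty, since otherwise there is nothing to prove. By Proposition \ref{prop:thick} and \eqref{Dlower},
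\begin{equation}\label{Esmall}
\sup_{M\setminus B_i}|E|\to0,\qquad\int_{M\setminus B_i}|E|^2\,dV\to0 .
\end{equation}

A hyperbolic limit based at points of $\del B_i$ cannot be $\HH^3$, because its base points would then lie in $\calG_{t_i}(\iota)$. By Proposition \ref{prop:incompressible}, $M$ is not simply connected. So $K_\gamma\in\{0,-1\}$ from now on.

\medskip
\noindent{\bf Construction of the hull.}
A set is \emph{totally convex} if it contains every geodesic segment, minimizing or not, whose endpoints it contains. By \eqref{hyp-asym}, $\{r\leq L\}$ is totally convex when $L$ is large depending on $i$. Let $W_i$ be the intersection of all closed totally convex sets containing $B_i$. It is compact, connected and totally convex. Let $\rho_i$ be the distance from $W_i$.

\begin{lemma}\label{lem:hull}
For large $i$, $\{\rho_i=1\}$ is a $\mathcal C^{1,1}$ surface. The set $\{\rho_i\leq1\}$ is a $\mathcal C^1$ limit of smooth domains $N$ such that $\del N$ has principal curvatures in $[\frac12,2]$ and the outward normal exponential map $\del N\times[0,\infty)\to\overline{M\setminus N}$ is a diffeomorphism.
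\end{lemma}

\begin{proof}
Any $y\in\del W_i$ lies in the closure of the thick part, so the curvature on $B(y,100)$ is $-1+o(1)$. With the metric pulled back by $\exp_y$, the ball of radius $100$ in $T_yM$ is convex, simply connected and negatively curved. The preimage of $W_i$ in it is convex, by total convexity. On the concentric ball of radius $10$, the distance to this preimage is the lift of $\rho_i$. Standard comparison for the distance to a convex set now shows that $\rho_i$ is $\mathcal C^{1,1}$ on $\{\frac12<\rho_i<2\}$, with
\[
(\tanh\rho_i-o(1))(g_i-d\rho_i^2)\leq\nabla^2\rho_i\leq(\coth\rho_i+o(1))(g_i-d\rho_i^2).
\]
Mollification \cite{GW} approximates $\rho_i$ in $\mathcal C^1$ and preserves these bounds up to an arbitrarily small error. Let $N$ be the sublevel set $\{\,\cdot\leq1\}$ of such an approximation. Since $\frac12<\tanh1$ and $\coth1<2$, its principal curvatures are as claimed.

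Outside $N$ the curvature is negative, so there are no focal points before the cut locus. If the cut locus of $N$ is nonempty, its closest point to $N$ is then the midpoint of a geodesic which leaves $N$ and returns to it, orthogonally at both ends. This geodesic lies in a fixed totally convex set $\{r\leq L\}$, so its length is bounded independently of the approximation. If such geodesics existed for arbitrarily good approximations, a limit of them would meet $\{\rho_i=1\}$ orthogonally at both ends. Extending it by length $1$ in both directions would give a geodesic with endpoints in $W_i$ which is not contained in $W_i$. This is impossible.
\end{proof}

Choose such a domain $N_i$, with approximation error at most $1/i$, and let $\Sigma_i=\del N_i$. Outside $N_i$, let $s$ be the distance from $N_i$, let $\nu=\nabla s$, and let $S$ be the shape operator of the level sets of $s$. Let $J$ be the area Jacobian of the normal flow, and define a function on $\Sigma_i$ by integrating along normal geodesics:
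\[
q_i=\int_0^\infty|E|^2J\,ds .
\]
Then $\int_{\Sigma_i}q_i\to0$ by \eqref{Esmall}.

\begin{lemma}\label{lem:normal}
We have $\int_{M\setminus N_i}|S-I|^2\,dV\leq C(1+\mathrm{Area}\,\Sigma_i)$. There is a diffeomorphism $\Mbar\to N_i$ whose restriction $\theta_i:(Y,\gamma)\to\Sigma_i$ has dilatation at most $C(1+q_i\circ\theta_i)$.
\end{lemma}

\begin{proof}
The Riccati equation reads $(S-I)'=-(S+I)(S-I)+O(|E|)$. It keeps the eigenvalues $\lambda_1\leq\lambda_2$ of $S$ in $[\frac12,2]$. Since $J'=(\lambda_1+\lambda_2)J$, we have $J\geq e^s$ and
\[
(|S-I|^2J)'\leq(\lambda_2-\lambda_1-2)|S-I|^2J+C|E||S-I|J\leq-\tfrac14|S-I|^2J+C|E|^2J .
\]
Integrating gives the first assertion.

We also have $|S-I|'\leq-|S-I|+C|E|$. So the logarithm of the dilatation of the normal flow is at most
\[
\int_0^\infty(\lambda_2-\lambda_1)\,ds\leq C+C\int_0^\infty|E|\,ds .
\]
Split the last integral at $s_0=\log(1+q_i)$. The first part is $o(1)s_0$ by \eqref{Esmall}. By Cauchy--Schwarz the second is at most $(q_ie^{-s_0})^{1/2}\leq1$. Hence the normal flow has dilatation at most $C(1+q_i)$ when $i$ is large.

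Now fix $i$. Since $g_i=h$ near infinity, $r-s$ is bounded. Along normal geodesics, $r''=1-(r')^2+O(e^{-2s})$ by \eqref{hyp-asym}. These two facts imply that $r'\to1$ uniformly. So for large $s$ the level set of $s$ is a graph $\{r=r_s(z)\}$ over $Y$, and its projection to $(Y,\gamma)$ has dilatation at most $2$. The domain which it bounds is identified with $\Mbar$ by stretching in $r$, and with $N_i$ by the normal flow. The composition is the required diffeomorphism.
\end{proof}

\noindent{\bf Limits of the hull.}
Let $H=\HH^3/\Gamma$ be a hyperbolic limit based at points of $\Sigma_i$. The sets $\Phi_i^{-1}(W_i)$ subconverge, in the Hausdorff sense on compact sets, to a nonempty closed set $W\subset H$. Because the $W_i$ are totally convex, the full preimage $\widetilde W\subset\HH^3$ is convex. By the Hessian bounds for $\rho_i$, the lifts of $\Phi_i^{-1}(\Sigma_i)$ converge locally in $\mathcal C^1$, as graphs, to the boundary $\widetilde\Sigma$ of the unit neighborhood of $\widetilde W$.

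Let $\Lambda\subset S^2$ be the ideal boundary of $\widetilde W$. Following outward normal geodesics to infinity defines a $\Gamma$-equivariant, locally bi-Lipschitz homeomorphism $\mathsf G:\widetilde\Sigma\to S^2\setminus\Lambda$; see \cite{EM}. A Jacobi field computation gives $|d\mathsf G(v)|=p\,|(I+S)v|$ almost everywhere. Here $p(y)$ is the continuous positive factor which relates the visual metric from $y$ to a fixed round metric on $S^2$, at the point $\mathsf G(y)$. Since $0\leq S\leq2$,
\begin{equation}\label{gauss}
|d\mathsf G|\leq3p,\qquad\int_{\widetilde\Sigma}p^2\,dA\leq4\pi .
\end{equation}

The surfaces $\Sigma_i$ lie in the thick part and have bounded second fundamental form. So their intrinsic injectivity radii exceed $100\eta$ for some fixed $\eta>0$. Let $\delta_i$ be the largest number such that $d_\gamma(z,z')\leq\delta_i$ implies $d_{\Sigma_i}(\theta_iz,\theta_iz')\leq\eta$. The next argument is modeled on Zalcman's rescaling lemma \cite{Zalcman}.

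\begin{lemma}\label{lem:equicont}
We have $\liminf\delta_i>0$. Consequently the components of $\Sigma_i$ have uniformly bounded diameter and area.
\end{lemma}

\begin{proof}
Suppose that $\delta_i\to0$. Choose $z_i,z_i'$ with $d_\gamma(z_i,z_i')\leq\delta_i$ and $d_{\Sigma_i}(\theta_iz_i,\theta_iz_i')=\eta$, and take the limit based at $\theta_i(z_i)$. We first show that $\Lambda$ has at most one point and that $\Gamma$ is trivial.

Fix an integer $n\geq2$, and let $D_i$ be the closed disc in $Y$ of radius $n\delta_i$ about $z_i$. The map $\theta_i$ sends each $\delta_i$-disc into an embedded $\eta$-ball. So for large $i$, the embedding $\Phi_i^{-1}\theta_i|_{D_i}$ lifts to $\HH^3$, with image in a fixed compact set depending on $n$. Compose the lift with the nearest point projection to $\widetilde\Sigma$ and then with $\mathsf G$. This gives an embedding $f_i:D_i\to S^2\setminus\Lambda$. All these maps are equivariant and $\theta_i$ is injective, so the image of $f_i$ contains no two distinct points of a $\Gamma$-orbit.

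By Lemma \ref{lem:normal} and \eqref{gauss}, the energy $\int_{D_i}|df_i|^2$ is at most a constant times the integral of $(1+q_i)p^2$ over the lifted disc. Since $\int q_i\to0$, the energy is at most $C$ for large $i$, with $C$ independent of $n$. By the length-area inequality, some circle about $z_i$ of radius between $\delta_i$ and $n\delta_i$ is mapped to a Jordan curve of length at most $C(\log n)^{-1/2}$.

The points $f_i(z_i)$ and $f_i(z_i')$ converge to two distinct points which do not depend on $n$. So for large $n$, the disc inside this circle is mapped onto the larger side of the Jordan curve. Thus $f_i(D_i)$ contains all of $S^2$ except for a cap of radius $C(\log n)^{-1/2}$. As $n$ is arbitrary, $\Lambda$ has at most one point. If $\Gamma$ had a nontrivial element $\phi$, we could fix four distinct points $\omega_1,\phi\omega_1,\omega_2,\phi\omega_2$ of $S^2$. A small cap contains at most one of them, so $f_i(D_i)$ would contain two points of one orbit. Hence $H=\HH^3$.

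We now contradict the minimality of $W_i$. Choose a closed half-space in $\HH^3$ which has a point of $W$ in its interior, and whose ideal boundary misses $\Lambda$. Its intersection with $W$ is compact, so it lies in some open ball $B$. Let $\psi$ be the hyperbolic sine of the signed distance to the bounding plane, positive in the half-space. Its Hessian is $\psi$ times the metric. Fix $0<\vep<\max_W\psi$ and let
\[
U_i=\Phi_i\big(B\cap\{\psi>\vep\}\big).
\]
For large $i$, this open set meets $W_i$, and it misses $B_i$ because $H=\HH^3$. Also $\psi\circ\Phi_i^{-1}$ is strictly convex on $\overline U_i$ and equals $\vep$ on $W_i\cap\del U_i$. A geodesic with endpoints in $W_i\setminus U_i$ lies in $W_i$. It cannot enter $U_i$, since $\psi\circ\Phi_i^{-1}$ would have an interior maximum along it. So $W_i\setminus U_i$ is a smaller closed totally convex set containing $B_i$, which is a contradiction.
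\end{proof}

\noindent{\bf The volume of the hull.}
For hyperbolic metrics, the next estimate is a form of the comparison between the volume of the convex core and the renormalized volume; cf.\ \cite{Schlenker}.

\begin{lemma}\label{lem:volume}
The volumes of the domains $N_i$ are uniformly bounded.
\end{lemma}

\begin{proof}
Let $a(s)$ be the area of the level set of $s$, let $v(s)$ be the volume it encloses, and let $\chi=\chi(Y)\leq0$. We write $O(1)$ for quantities bounded independently of $i$ and $s$. By Lemmas \ref{lem:normal} and \ref{lem:equicont}, $a(0)=O(1)$ and $\int|S-I|^2\,dV=O(1)$. We have
\begin{equation}\label{aprime}
a'=2a+\int_{\{s=\mathrm{const}\}}\tr(S-I).
\end{equation}
Hence $(e^{-s}\sqrt a)'\leq e^{-s}\big(\int_{\{s=\mathrm{const}\}}|S-I|^2\big)^{1/2}$, and so $a(s)\leq Ce^{2s}$.

The tensor $G=E-\frac12\sigma g_i$ is divergence-free and has compact support. The Gauss equation says that the level sets of $s$ have intrinsic curvature $\tr(S-I)+\det(S-I)-G(\nu,\nu)$. Insert this in \eqref{aprime}, apply Gauss--Bonnet, and integrate in $s$. For large $s$ we find
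\[
v(0)=v(s)-\tfrac12a(s)+\pi\chi s+\tfrac12\int_{M\setminus N_i}G(\nu,\nu)\,dV+O(1).
\]
Next, $\dv(G\nu)=\langle G,S\rangle=-\frac12\sigma-G(\nu,\nu)+\langle G,S-I\rangle$. When we integrate this over $M\setminus N_i$, the boundary term on $\Sigma_i$ and the last term contribute $O(1)$, by \eqref{Esmall}. Therefore
\begin{equation}\label{v0}
v(0)=v(s)-\tfrac12a(s)+\pi\chi s-\tfrac14\int_{M\setminus N_i}\sigma\,dV+O(1).
\end{equation}

Let $\calV_i=\int_M(dV_{g_i}-dV_h)$. For large $s$, the level set is a graph $\{r=r_s(z)\}$ in the region where $g_i=h$. By \eqref{hyp-asym},
\[
v(s)=\calV_i+\tfrac12\int_Y(e^{2r_s}-K_\gamma r_s)\,dA_\gamma+O(1),\qquad a(s)\geq\int_Ye^{2r_s}\,dA_\gamma-O(1).
\]
If $K_\gamma=-1$, then $Y$ has area $-2\pi\chi$, and Jensen's inequality with $a(s)\leq Ce^{2s}$ gives $\frac12\int_Yr_s\leq-\pi\chi s+O(1)$. If $K_\gamma=0$, then $\chi=0$. In both cases $v(s)-\frac12a(s)+\pi\chi s\leq\calV_i+O(1)$, and \eqref{v0} becomes
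\[
\Vol N_i\leq\calV_i-\tfrac14\int_{M\setminus N_i}\sigma\,dV+O(1).
\]
Finally, apply the first inequality of \eqref{Fineq} on $N_i$ and the second outside it:
\[
\calH(g_i)=\calV_i+\int_M(F-1)\,dV\geq\calV_i-\tfrac34\Vol N_i-\tfrac14\int_{M\setminus N_i}\sigma\,dV\geq\tfrac14\Vol N_i-O(1).
\]
The left side is bounded by Proposition \ref{prop:dissipation}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dense}]
Take a limit $H$ based at points of $\Sigma_i$, and let $N$ be the closed unit neighborhood of $W$ in $H$. By Lemmas \ref{lem:equicont} and \ref{lem:volume}, $\del N$ is compact and nonempty, and $N$ has finite volume. Since $\widetilde W$ is convex, $H$ is geometrically finite. Points outside $W$ are limits of points of $\calG_{t_i}(\iota)$, so $\{\inj<\iota\}\subset W$. A cusp neighborhood of rank one has infinite volume, so all cusps of $H$ have rank two.

Remove small cusp neighborhoods from $N$. The result is a compact connected manifold $X$ whose interior is diffeomorphic to $H$. After a $\mathcal C^1$-small adjustment near $\del N$, the maps $\Phi_i$ embed $X$ in $N_i$ and take $\del N$ onto a union of components of $\Sigma_i$.

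Suppose that $H$ has a cusp. Since $\pi_1M$ contains no $\ZZ^2$, the image of each cusp torus is compressible in $N_i\cong\Mbar$. By irreducibility, it either lies in a ball or bounds a solid torus. Proposition \ref{prop:incompressible} excludes the first case for large $i$. It also shows that no slope is the meridian for infinitely many $i$. The solid tori lie on the side away from $\Phi_i(X)$, because $\Phi_i(X)$ meets $\del N_i$. Thus $N_i$ is a Dehn filling $X_i$ of $X$, and (H3) applies.

The diffeomorphisms $\Mbar\to X_i$ of Lemma \ref{lem:normal} restrict to the maps $\Phi_i^{-1}\theta_i:Y\to\del N$. Fix a finite $\delta$-net in $Y$ with $0<\delta<\liminf\delta_i$, and pass to a subsequence so that these maps converge on the net. For large indices, any two of them then differ by less than $10\eta$ everywhere, so they are homotopic. The conformal infinities in (H3) converge, so these boundary maps are homotopic to $K$-quasiconformal maps with $K$ independent of $i$. By (H2) and (H1), the lengths of closed geodesics in the hyperbolic manifolds $X_i$ have a positive lower bound. This contradicts (H3).

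So $H$ has no cusps. Then $\Phi_i(X)$ is open and closed in $N_i$, hence equals $N_i$. The sets $N_i\supset B_i$ therefore have bounded diameter. In view of \eqref{hatclose}, this proves the proposition.
\end{proof}

\section{Convergence of the flow}\label{sec:convergence}

We have now brought the flow into the perturbative regime. Since $E$ need not be square integrable, we work in $L^p$ with $p>2$.

\begin{lemma}\label{lem:Lp}
Let $2<p\leq3$ and $\lambda_p=12(p-1)p^{-2}-2$. At nonsingular times,
\[
\frac1p\frac d{dt}\int_M|E|^p\,dV\leq-\big(\lambda_p-C\sup_M|E|\big)\int_M|E|^p\,dV,
\]
where $C$ is universal.
\end{lemma}

\begin{proof}
For a symmetric two-tensor $U\in W^{1,2}$, expand $\int(\frac12|d^\nabla U|^2+|\dv U|^2)\geq0$ and commute derivatives. This gives Koiso's inequality \cite{Koiso},
\[
\int|\nabla U|^2\geq\int\big(3|U|^2-(\tr U)^2-C|E||U|^2\big).
\]
Take $U=|E|^{p/2-1}E$ and put $c_p=4(p-1)/p^2\leq1$. Since $|\nabla|E||\leq|\nabla E|$,
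\[
|E|^{p-2}\big(|\nabla E|^2+(p-2)|\nabla|E||^2\big)\geq c_p|\nabla U|^2 .
\]
Lemma \ref{lem:finite} justifies integration by parts, because $x^p$ is integrable. By \eqref{evolE},
\[
\frac1p\frac d{dt}\int|E|^p\leq\int\big(-c_p|\nabla U|^2+2|U|^2-2(\tr U)^2+C|E||U|^2\big).
\]
Koiso's inequality now gives the result, since $\lambda_p=3c_p-2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $t_i$ from Proposition \ref{prop:dense}. By Proposition \ref{prop:thick} and volume comparison, $\sup_M|E(t_i)|\to0$ and the unit balls of $g(t_i)$ have volumes bounded below. Moreover $\|E(t_i)\|_{L^3}\to0$. This follows from \eqref{Dlower} on $\{r\leq2c(1+t_i)\}$, and from Proposition \ref{prop:exterior} on its complement. Put
\[
\vep_i=\|E(t_i)\|_{L^\infty}+\|E(t_i)\|_{L^3}\to0 .
\]

Fix a small $\vep_0>0$. Consider the maximal interval starting at $t_i$ on which $|E|\leq\vep_0$ and $\frac12g(t_i)\leq g(t)\leq2g(t_i)$. There $R<0$, so no surgery occurs. Since $\lambda_3=\frac23$, Lemma \ref{lem:Lp} gives $\|E(t)\|_{L^3}\leq\vep_ie^{-(t-t_i)/2}$. We apply the maximum principle to $|E|$ for $t\leq t_i+1$, and the local mean value inequality for later times, to get
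\[
\sup_M|E(t)|\leq C\vep_ie^{-(t-t_i)/2}
\]
with $C$ independent of $i$. For large $i$ this improves both defining conditions, so the interval is $[t_i,\infty)$. In particular there are finitely many singular times, and by Lemma \ref{lem:finite} and (S2) each involves finitely many surgeries.

Since $\sup_M|E|$ is integrable in time, Lemma \ref{lem:Lp} now gives $\|E(t)\|_{L^p}=O(e^{-\lambda_pt})$ for every $p\in(2,3]$. Interior estimates give the same decay for $\sup_M|\nabla^jE|$, and $\lambda_p\to1$ as $p\to2$. Integrating \eqref{nrf}, we see that $g(t)$ converges at the stated rate to a complete metric $g_\infty$ with $E(g_\infty)=0$.

The convergence is uniform on $M$, and $|g(t)-h|_h$ tends to zero at infinity for each $t$. Hence so does $|g_\infty-h|_h$. The identity map $(M,h)\to(M,g_\infty)$ therefore lifts to a bi-Lipschitz map of $\HH^3$ which is asymptotically isometric near each point of the domain of discontinuity of $h$. Its extension to $S^2$ is a quasiconformal conjugacy between the two Kleinian groups, and it is conformal on the domain of discontinuity. The limit set has measure zero, so this extension is a M\"obius transformation. Thus $g_\infty$ is isometric to $h$.
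\end{proof}

\section{Application to the volume-renormalized mass}\label{sec:app}

Let $M'$, $g$ and $h$ be as in Theorem \ref{thm:mass}. The volume-renormalized mass is
\[
m_{VR}(g)=\lim_{L\to\infty}\Big[\int_{\{r=L\}}(\dv_hg-d\tr_hg)(\del_r)\,dA_h+4\big(\Vol_g\{r\leq L\}-\Vol_h\{r\leq L\}\big)\Big],
\]
where the two volumes are taken in $M'$ and in $M$ respectively. The limit exists under our hypotheses \cite{DKM}. If $\mu>2$ the boundary term tends to zero, and Theorem \ref{thm:mass} then says that $h$ minimizes the renormalized volume among such metrics with $R\geq-6$.

\begin{proof}[Proof of Theorem \ref{thm:mass}]
Let $g_L$ equal $g$ for $r\leq L$, and $h+U$ for $r\geq L$, where $U=\zeta(r-L)(g-h)$. The linearization of scalar curvature at $h$ is $U\mapsto\dv\dv U-\Delta\tr U+2\tr U$. Since $F(-6)=1$ and $F'(-6)=-\frac14$, on the shell $\{L\leq r\leq L+1\}$ we have
\[
F(R(g_L))\,dV_{g_L}-dV_h=\Big[-\tfrac14\dv(\dv U-d\tr U)+O(e^{-2\mu L})\Big]dV_h .
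\]
The integral of the error term tends to zero as $L\to\infty$, because $\mu>1$. The divergence theorem and Proposition \ref{prop:positive} give
\begin{equation}\label{massid}
0\leq\lim_{L\to\infty}4\calH(g_L)=m_{VR}(g)-4\int_{M'}(1-F(R))\,dV_g .
\end{equation}
As $4(1-F)=\frac1{12}(36-R_-^2)$, this is the asserted inequality.

Suppose that $R\geq-6$ and $m_{VR}(g)=0$. Then $R\equiv-6$ and the limit in \eqref{massid} is zero. That limit is nonnegative for every compactly supported perturbation of $g$. So $g$ is a critical point of $\int F(R)\,dV$, and \eqref{gradH} gives $E(g)=0$.
\end{proof}

\end{document}
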